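\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\E{{\bf E}}
\def\Pr{{\bf Pr}}
\def\whp{{\bf whp}}
\def\Whp{{\bf Whp}}
\def\e{\epsilon}
\def\l{\lambda}
\def\cE{{\cal E}}
\def\cL{{\cal L}}
\def\cS{{\cal S}}
\def\cT{{\cal T}}
\def\cB{{\cal B}}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\HH{\mathbb{H}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Component structure of the level sets of an eigenvector of a random regular graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\psi$ be an eigenvector of the random regular graph $G_r$, $r\ge3$ constant, and let $\Gamma(h)$ be the subgraph induced by the vertices at which $\psi>h$. Elon and Smilansky conjectured in 2010 that $\Gamma(h)$ has a percolation transition, located at the critical level $h_c$ of a Gaussian wave on the $r$-regular tree. We prove this for all but $o(n)$ of the $n$ eigenvectors. For $h<h_c$ there is a unique giant component, whose size we determine, and for $h\ge h_c$ every component has size $o(n)$. We also find the asymptotic number of nodal domains, and show that for $r\ge8$ exactly two of them are giant. As part of the proof we show that all but $o(n)$ eigenvectors are locally Gaussian waves of variance one.
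\end{abstract}

\section{Introduction}

Let $G_r$ be a uniformly random simple $r$-regular graph on $[n]$, where $r\ge3$ is constant, and let $A$ be its adjacency matrix. Take an eigenvector $\psi$ of $A$, scaled so that $\|\psi\|^2=\sum_v\psi(v)^2=n$. For real $h$, the \emph{level graph} $\Gamma(h)$ is the subgraph induced by $\{v:\psi(v)>h\}$. It shrinks from $G_r$ to the empty graph as $h$ increases. At what level does it break up, and how many large components does it have before then?

The conjectured answer comes from the $r$-regular tree $T$, with root $o$. Let $I=[-2\sqrt{r-1},2\sqrt{r-1}]$ be the spectrum of $T$. For $\l\in I$, the \emph{Gaussian wave} $\Psi_\l$ is the unique automorphism invariant centred Gaussian process on $T$ which has variance one and satisfies $\sum_{u\sim v}\Psi_\l(u)=\l\Psi_\l(v)$ for all $v$. Let $C(o)$ be the component of $o$ in $\{\Psi_\l>h\}$, and put
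\[
\theta(\l,h)=\Pr(|C(o)|=\infty),\qquad h_c(\l)=\sup\{h:\theta(\l,h)>0\}.
\]
Elon \cite{E2} showed that $h_c(\l)$ is finite. Elon and Smilansky \cite{ES} observed numerically that the level graphs of an eigenvector with eigenvalue $\l$ lose their giant component at $h_c(\l)$, and conjectured that the Gaussian wave describes this transition.

Asymptotic notation refers to $n\to\infty$, and \whp\ means with probability $1-o(1)$. We write $C_1(h)$ and $C_2(h)$ for the largest and second largest components of $\Gamma(h)$. By $\psi_1,\dots,\psi_n$ we denote an orthogonal basis of real eigenvectors, scaled as above, with eigenvalues $\l_1,\dots,\l_n$. If there are multiple eigenvalues, the results hold for every choice of basis.

\medskip\noindent{\bf Component structure of level sets and nodal domains.}

\begin{theorem}\label{main}
The function $\theta$ is continuous on $I\times\R$. Let $\e>0$ be constant. Then \whp, for all but at most $\e n$ indices $i$, we have $\l_i\in I$ and the level graphs of $\psi_i$ satisfy, simultaneously for all $h$,
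\[
\big||C_1(h)|-\theta(\l_i,h)n\big|\le\e n,\qquad |C_2(h)|\le\e n.
\]
\end{theorem}

By continuity, $\theta(\l,h)>0$ if and only if $h<h_c(\l)$.

The \emph{nodal domains} of $\psi$ are the components induced by $\{\psi>0\}$ and by $\{\psi<0\}$. With $h=0$, let $\nu(\l)=\E\big(|C(o)|^{-1};\Psi_\l(o)>0\big)$.

\begin{corollary}\label{nodal}
Let $\e>0$ be constant. \Whp\ the following hold for all but at most $\e n$ indices $i$.
\begin{description}
\item[(a)] The number of nodal domains of $\psi_i$ is within $\e n$ of $2\nu(\l_i)n$.
\item[(b)] The largest positive and the largest negative nodal domain both have size within $\e n$ of $\theta(\l_i,0)n$. All others have size at most $\e n$.
\end{description}
We have $\nu(\l)>0$ for $\l<2\sqrt{r-1}$. We have $\theta(\l,0)>0$ for $\l>-r\cos(2\pi/r)$, and hence throughout $I$ if $r\ge8$. If $r=3$ and $\l\le0$ then $\theta(\l,0)=0$.
\end{corollary}

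\noindent{\bf Eigenvectors as Gaussian waves.}

Theorem \ref{main} combines a local statement with a global one. For $\psi\in\R^n$, let $\cL(\psi)$ be the law of the lift of $\psi$ to $T$ under a uniformly random covering map $T\to G_r$. This law records the values of $\psi$ around a random vertex. Fix a metric $\dist$ for weak convergence of laws on $\R^T$. We call $\psi$ a \emph{$(\l,\delta)$-wave} if
\[
\|(A-\l)\psi\|\le\delta\sqrt n\qquad\text{and}\qquad\dist(\cL(\psi),\Psi_\l)\le\delta .
\]

\begin{theorem}\label{gauss}
Let $\delta>0$ be constant. \Whp, for all but at most $\delta n$ indices $i$, we have $\l_i\in I$ and $\psi_i$ is a $(\l_i,\delta)$-wave.
\end{theorem}

\begin{theorem}\label{wave}
For all $\e>0$ and $b\ge1$ there is $\delta>0$ such that \whp\ the following holds. For every $\l\in I$, every $(\l,\delta)$-wave $\psi$ with $\|\psi\|\le b\sqrt n$, and every $h$,
\[
\big||C_1(h)|-\theta(\l,h)n\big|\le\e n,\qquad |C_2(h)|\le\e n.
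\]
\end{theorem}

Some comments on the scope of these results.
\begin{itemize}
\item Theorem \ref{gauss} is the density one form of Berry's random wave conjecture \cite{Be} for $G_r$, which was proposed by Elon \cite{E1}.
\item Local statistics alone do not show that a giant component is unique. Uniqueness is the main content of Theorem \ref{wave}, and that theorem has no exceptional vectors.
\item We do not prove that the exceptional set in Theorems \ref{main} and \ref{gauss} is empty. Nor do we obtain a bound on $|C_2(h)|$ better than $o(n)$.
\end{itemize}

\subsection{Previous work}

The conjecture of \cite{ES} is a graph analogue of the percolation model of Bogomolny and Schmit \cite{BoS} for chaotic eigenfunctions. The closest rigorous result is due to Backhausz and Szegedy \cite{BS}. It says that every nontrivial eigenvector of $G_r$ is locally close to $\sigma\Psi_\l$ for some $\sigma\in[0,1]$, and we use it below. It allows $\sigma=0$, in which case it says nothing about nodal domains. He, Huang and Yau \cite{HHY} proved that $\sigma=1$ for eigenvectors at the edge of the spectrum. In the bulk, the delocalization bounds of Bauerschmidt, Huang and Yau \cite{BHY} and Huang and Yau \cite{HY} lose a power of $\log n$, and so do not exclude $\sigma=0$. Universality of the bulk eigenvalue statistics has recently been announced in \cite{OA}. We do not use that work, and claim no priority over it for the auxiliary resolvent estimate in Lemma \ref{local}.

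Nodal domains of random graphs were studied by Dekel, Lee and Linial \cite{DLL}. Ganguly, McKenzie, Mohanty and Srivastava \cite{GMMS} showed that every eigenvector of $G_r$ with $\l<-2\sqrt{r-2}-\e$ has at least $n/\log^{O(1)}n$ of them. For the Gaussian free field on $G_r$, the level set transition is known from Ab\"acherli and \v{C}ern\'y \cite{AC}, Conchon-Kerjan \cite{CK} and \v{C}ern\'y \cite{Ce}. That field has its own randomness, whereas an eigenvector is determined by the graph.

Our method comes from the work of Cooper and Frieze \cite{CF} on the vacant set of a random walk. They observed that the graph induced by the vacant set can be exchanged for any other graph with the same degrees without disturbing the walk, so that it is uniformly distributed. We make such an exchange inside a level set. An exact eigenvector does not survive it, but an approximate eigenvector does, provided we only exchange edges whose ends carry almost the same values. A volume computation shows that the passage from exact to approximate eigenvectors costs an arbitrarily small exponential factor.

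We use three other known devices. These are sprinkling in the configuration model, as in Bollob\'as and Riordan \cite{BR}; resampling the edges around a vertex, as in \cite{BHY,HY}; and the hyperbolic convexity argument of Froese, Hasler and Spitzer \cite{FHS}.

\section{Uniformity}

We work in the configuration model \cite{Bo}. Each vertex consists of $r$ points, and $F$ is a uniformly random pairing of the $rn$ points. We write $[x]$ for the vertex containing the point $x$, and $x'$ for the partner of $x$. The pairs are the edges of a multigraph, for which $(A\phi)(v)=\sum_{x\in v}\phi([x'])$. This multigraph is simple with probability bounded away from zero, and is then distributed as $G_r$. So statements that hold \whp\ for $F$ also hold \whp\ for $G_r$.

Call $F$ \emph{nice} if, for all but at most $\sqrt n$ vertices, the ball of radius $\log\log n$ is a tree. A first moment calculation shows that $F$ is nice \whp. For nice pairings the eigenvalue distribution converges to the Kesten--McKay law \cite{McK}, which has a bounded density $\rho$ supported on $I$.

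Fix a set $\Lambda\subseteq[n]$ and a colouring of $[n]$ by integers. \emph{Mark} each pair of $F$ independently with probability $p$. A pair, and each of its points, is \emph{loose} if the pair is marked and both of its ends lie in $\Lambda$. The \emph{type} of a loose point $x$ is $(i,j)$, where $i$ is the colour of $[x']$ and $j$ is the colour of $[x]$. The \emph{history} consists of the pairs that are not loose, their marks, and the types of the loose points. For disjoint sets $X_1,X_2$ of loose points, define
\[
\ov(X_1,X_2)=\sum_{i,j}\min\big\{|X_1(i,j)|,\,|X_2(j,i)|\big\},
\]
where $X(i,j)$ is the set of points of $X$ of type $(i,j)$.

\begin{lemma}\label{unif}\
\begin{description}
\item[(a)] Given the history, the loose points are paired uniformly at random, subject to type $(i,j)$ being paired with type $(j,i)$.
\item[(b)] If $X_1,X_2$ are determined by the history, then the conditional probability that no pair joins $X_1$ to $X_2$ is at most $\exp\{-\ov(X_1,X_2)^2/(4rn)\}$.
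\end{description}
\end{lemma}

\begin{proof}
(a) Replacing the loose pairs by any other admissible pairing, with all new pairs marked, preserves the history. It also preserves the number of marks, and hence the probability of the outcome.

(b) For $t=(i,j)$, let $n_t$ be the number of loose points of type $t$, and let $m_t$ be the corresponding term of $\ov(X_1,X_2)$. Expose the partners of the points of $X_1(i,j)$ one at a time. This takes at least $m_t/2$ steps. Until a point of $X_2(j,i)$ is hit, each step hits one with probability at least $m_t/n_t$. So none is hit with probability at most $\exp\{-m_t^2/(2n_t)\}$. The pairings for different sets $\{i,j\}$ are independent, and each such set gives at most two types. The required probability is therefore at most $\exp\{-\sum_tm_t^2/(4n_t)\}$. Now use the Cauchy--Schwarz inequality and $\sum_tn_t\le rn$.
\end{proof}

It is essential that the bound in (b) does not depend on the number of colours.

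The second exchange takes place at one vertex. Independently of $F$, choose a uniform vertex $v$, list its points $x_1,\dots,x_r$ in random order, and choose independent uniform points $y_1,\dots,y_r$. The choice is \emph{clean} if $v$ and the $3r$ vertices $[x_j'],[y_j],[y_j']$ are all distinct. In that case, form $\tilde F$ by replacing the pairs $x_jx_j'$ and $y_jy_j'$ with $x_jy_j$ and $x_j'y_j'$ for each $j$, and put $\tilde y_j=x_j'$. Otherwise put $\tilde F=F$ and $\tilde y_j=y_j$.

\begin{lemma}\label{switch}
The choice is clean with probability $1-O(1/n)$, and $(\tilde F,(x_j),(\tilde y_j))$ has the same distribution as $(F,(x_j),(y_j))$.
\end{lemma}

\begin{proof}
Any two of the listed vertices coincide with probability $O(1/n)$. The operation is an involution of a uniform probability space.
\end{proof}

\section{Survival probabilities}

In this section we work on $T$, with $\Psi=\Psi_\l$. Direct the edges away from $o$. An edge $(u,v)$ has \emph{value} $(\Psi(u),\Psi(v))$, and its \emph{generation} is the distance from $o$ to $v$.

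We recall the Markov property of the wave \cite{E2}. Condition on $\Psi$ up to distance $g\ge1$ from $o$, and let $(u,v)$ be an edge of generation $g$ with value $(a,b)$. Then the values at the $r-1$ children of $v$ are distributed as
\begin{equation}\label{markov}
\frac{\l b-a}{r-1}+s(Z_i-\bar Z),\qquad s^2=\frac{r^2-\l^2}{r(r-1)}>0,
\end{equation}
independently for different $v$. Here the $Z_i$ are independent standard normals with average $\bar Z$. Indeed, the eigenvalue equation fixes the sum of these values. By symmetry, their differences are uncorrelated with the values conditioned on, and with the differences at other vertices of the same generation.

Since $r\ge3$, two applications of \eqref{markov} give the following.
\begin{description}
\item[(D)] Given the value $(a,b)$ of an edge, the value of a specified descendant edge two generations later has a density on $\R^2$. The density is positive, and is jointly continuous in its argument, $a$, $b$ and $\l$.
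\end{description}

We use two standard consequences of the mass transport principle; see H\"aggstr\"om \cite{Ha}. First, in an invariant process on $T$, almost surely no infinite component contains a finite nonzero number of edges of an invariantly defined kind. Second, finite trees have average degree less than two, and so every invariant random subgraph $H$ of $T$ satisfies
\begin{equation}\label{excess}
\E\big(\deg_H(o)-2;\,o\in H\big)\le(r-2)\Pr(o\text{ is in an infinite component of }H).
\end{equation}
Applying \eqref{excess} to $\{\Psi>h\}$ shows that $\theta(\l,h)\to1$ as $h\to-\infty$. Clearly $\theta(\l,h)\to0$ as $h\to\infty$. Both limits are uniform in $\l$.

Fix $\l,h$ and let $K=(h+1,h+2)^2$. Say that $o$ is \emph{$(N,L)$-fertile} if, for some $g\le L$, the component $C(o)$ contains at least $N$ edges of generation $g$ with values in $K$. Mark the edges of $T$ with probability $p$, independently of each other and of $\Psi$.

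\begin{lemma}\label{tree}
Suppose that $\theta(\l,h)>0$.
\begin{description}
\item[(a)] For every $N$, almost surely on $\{|C(o)|=\infty\}$, the root is $(N,L)$-fertile for some $L$.
\item[(b)] There are $p,c\in(0,1)$ such that the following holds for $\Psi_{\l'}$, for all $(\l',h')$ near $(\l,h)$. Let $B\subseteq K$ be open, with area at least $1/2$, and condition on any value in $K$ for an edge $(u,v)$. Then with probability at least $c$ there is a directed path $v,v_1,v_2$ such that $(v_1,v_2)$ is marked and has value in $B$, and an infinite unmarked directed path in $\{\Psi_{\l'}>h'\}$ starts at $v_2$.
\end{description}
\end{lemma}

\begin{proof}
Let $K_j=[h+1/j,h+j]^2$. By mass transport, if $C(o)$ is infinite then for some $j$ it has infinitely many edges with values in $K_j$.

We first exclude the case $r=3$, $\l\le0$, $h\ge0$. In this case, for an edge of $C(o)$, the two values in \eqref{markov} have sum $\l b-a\le-a<0$. So at most one exceeds $h$, and if $(a,b)\in K_j$ then with probability bounded below neither does. Thus $C(o)$ is a union of at most three paths from $o$. By the conditional Borel--Cantelli lemma, none of them has infinitely many edges with values in $K_j$. Hence
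\begin{equation}\label{cubic}
\theta(\l,h)=0\qquad\text{if } r=3,\ \l\le0,\ h\ge0 .
\end{equation}

In every other case, there is a nonempty open set of values $(a,b)\in(h,\infty)^2$ for which two children exceed $h$ with positive probability. For $r\ge4$ any value will do. For $r=3$ we need $\l b-a>2h$. Take $b$ large if $\l>0$, and take $a,b$ close to $h$ if $h<0$.

(a) By (D), an edge of $C(o)$ has, with positive probability, two descendant edges in $C(o)$ three generations later. Repeat this, and then use (D) to move into $K$. We find that with positive probability the edge has $N$ descendants in $C(o)$ in one generation, all with values in $K$. A further use of (D), at the start, bounds this probability below uniformly for starting values in $K_j$. So on $\{|C(o)|=\infty\}$, the conditional probability that $o$ is fertile for some $L$, given the first $g$ generations, does not tend to zero. L\'evy's zero--one law gives (a).

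(b) Since $\theta>0$, (D) shows that an edge with any value in $(h,\infty)^2$ begins an infinite directed path in $\{\Psi>h\}$ with positive probability. Let $H_\infty$ be the union of the doubly infinite paths in $\{\Psi>h\}$. All its degrees are at least two. By the branching established above, $o$ has degree at least three in it with positive probability. So the left side of \eqref{excess} is positive for $H_\infty$.

Let $H_\ell$ be formed by the middle edges of the paths of length $2\ell+1$ in $\{\Psi>h\}$. Then $H_\ell$ decreases to $H_\infty$, so the left side of \eqref{excess} is positive for some $H_\ell$. This expectation depends only on a bounded ball. It therefore stays above a positive constant if we change $(\l,h)$ slightly to $(\l',h')$ and allow only unmarked paths, provided $p$ is small. By \eqref{excess}, the probability that $o$ starts an infinite unmarked path in $\{\Psi_{\l'}>h'\}$ is then bounded below.

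Let $q(a,b)$ be the probability that such a directed path starts at the head of an edge with value $(a,b)$. It follows that the integral of $q$ over the intersection of $(h',\infty)^2$ with some fixed bounded set is bounded below. By (D), $q$ is bounded below on $K$. Finally, by (D) again, the probability that $(v_1,v_2)$ is marked and has value in $B$ is bounded below, uniformly in $B$.
\end{proof}

\begin{corollary}\label{cont}
The function $\theta$ is uniformly continuous on $I\times\R$.
\end{corollary}

\begin{proof}
It is the decreasing limit of the continuous functions $\Pr(|C(o)|\ge k)$. So it is upper semicontinuous, and is continuous where it vanishes. Suppose that $\theta(\l,h)>0$, and keep $K$ fixed. Stop at the first generation that witnesses fertility, and apply Lemma \ref{tree}(b) to $N$ of its edges. For $(\l',h')$ near $(\l,h)$ this gives
\[
\theta(\l',h')\ge\Pr_{\l',h'}\big(o\text{ is $(N,L)$-fertile}\big)-(1-c)^N.
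\]
Let $(\l',h')\to(\l,h)$, then $L\to\infty$, and then $N\to\infty$. By Lemma \ref{tree}(a), $\theta$ is lower semicontinuous at $(\l,h)$. Uniformity follows from the limits as $h\to\pm\infty$.
\end{proof}

\section{The level graphs $\Gamma(h)$ of a wave}

\subsection{Estimates of volume}

Fix $\l\in I$ and a constant $\eta\in(0,1)$, and put $\tau=\eta^{3/4}$. Define
\[
|\phi|_F^2=\|(A-\l)\phi\|^2+\eta^2\|\phi\|^2,\qquad \cE_F=\{\phi\in\R^n:|\phi|_F\le\tau\sqrt n\}.
\]
Let $V_n$ be the volume of a Euclidean ball of radius $\tau\sqrt n$ in $\R^n$, multiplied by
\[
\exp\Big\{-\frac n2\int\log\big((x-\l)^2+\eta^2\big)\rho(x)\,dx\Big\}.
\]
Given $F$, let $\xi$ be a centred Gaussian vector with covariance $\tau^2((A-\l)^2+\eta^2)^{-1}$. Let $Z$ be the centred Gaussian vector in $\R^2$ whose covariance is that of the corresponding operator on $T$, restricted to an edge. It is nondegenerate and exchangeable. As $\rho$ is bounded, its coordinates have variance $O(\tau^2/\eta)=O(\eta^{1/2})$, with a constant depending only on $r$.

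\begin{lemma}\label{volume}
We have $\E\vol(\cE_F)\le e^{o(n)}V_n$. The following hold uniformly for nice $F$.
\begin{description}
\item[(a)] With probability $1-o(1)$, we have $|\xi|_F=(1+o(1))\tau\sqrt n$, and the density of $\xi$ at its sampled value is $e^{o(n)}/V_n$.
\item[(b)] For all but $o(n)$ edges $uv$, the law of $(\xi(u),\xi(v))$ is within $o(1)$ of that of $Z$ in total variation. For all but $o(n^2)$ pairs of edges, the joint law is within $o(1)$ of that of two independent copies of $Z$.
\end{description}
\end{lemma}

\begin{proof}
The volume of $\cE_F$ is that of the ball, multiplied by $\det((A-\l)^2+\eta^2)^{-1/2}$. Approximate $\log((x-\l)^2+\eta^2)$ uniformly on $[-r,r]$ by a polynomial. At a vertex far from all short cycles, the diagonal entry of a polynomial in $A$ takes its value on $T$. So $\vol(\cE_F)=e^{o(n)}V_n$ for nice $F$.

In the same way, for each $\gamma>0$ there are $\ell$ and $0<\gamma'\le1/(4\ell)$ such that $\vol(\cE_F)\le e^{\gamma n}V_n$ unless $F$ has $m=\lceil\gamma'n\rceil$ disjoint cycles of length at most $\ell$. The expected number of such families of cycles is at most
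\[
\frac1{m!}\Big(\sum_{j\le\ell}\frac{(nr^2)^j}{(rn/2)^j}\Big)^m=e^{-\Omega(n\log n)}.
\]
Since $\vol(\cE_F)\le e^{O(n)}V_n$ always, the bound on $\E\vol(\cE_F)$ follows.

For (a), make the linear change of variables that turns $\xi$ into a standard Gaussian vector and $\cE_F$ into the ball of radius $\sqrt n$. That ball has volume $(2\pi e)^{n/2}e^{o(n)}$. The standard density at radius $(1+o(1))\sqrt n$ is $(2\pi e)^{-n/2}e^{o(n)}$.

For (b), polynomial approximation shows that the covariance on all but $o(n)$ edges tends to that of $Z$. The covariance matrix of $\xi$ has bounded norm, so the sum of the squares of its entries is $O(n)$. Hence all but $o(n^2)$ of its entries are $o(1)$. Centred Gaussian laws whose covariances converge to a nondegenerate limit converge in total variation.
\end{proof}

\subsection{The giant component}

\begin{lemma}\label{giant}
Fix $\l\in I$, $h\in\R$, $\e>0$ and $b\ge1$. There is $\delta>0$ such that \whp\ every $(\l,\delta)$-wave $\psi$ with $\|\psi\|\le b\sqrt n$ has $|C_1(h)|\ge(\theta(\l,h)-4\e)n$.
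\end{lemma}

\begin{proof}
We may assume that $\theta=\theta(\l,h)>4\e$. Take $p,c$ from Lemma \ref{tree}(b). Choose $N$ with $(1-c)^N\le\e/4$. Then choose $L$ so that $o$ is $(N,L)$-fertile with probability at least $\theta-\e/2$. Put
\[
\alpha=\frac{\e}{2r^{L+3}},\qquad\beta=\frac{\alpha^2}{64r},\qquad k=\lceil4/\beta\rceil .
\]
We next choose $\eta$ sufficiently small, and finally $\delta\le\eta$ sufficiently small. In particular, $\beta$ does not depend on $\eta$.

Mark the pairs of $F$ with probability $p$. For $\Lambda\subseteq[n]$, a \emph{block} is a component, with at least $k$ vertices, of the graph formed on $\Lambda$ by the unmarked pairs. Given $\phi\in\R^n$, give vertex $v$ the colour $\lfloor\phi(v)/\eta\rfloor$. Say that $\phi$ \emph{splits} the marked pairing if $\phi\in(1+(b+2)\eta^{1/4})\cE_F$, and there are
\begin{description}
\item[(i)] a set $\Lambda$ differing from $\{\phi>h\}$ in at most $\eta^{1/7}n$ vertices, and
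\item[(ii)] a division of its blocks into two classes, such that the sets $X_1,X_2$ of loose points in the two classes have $\ov(X_1,X_2)\ge\alpha n/4$ and are joined by no pair.
\end{description}
Let $Y$ be the volume of the set of splitting vectors. We bound $\E Y$ from above and from below.

\medskip\noindent{\bf Upper bound.}
Fix $\phi$. For small $\eta$ there are at most $e^{\beta n/4}$ sets $\Lambda$ as in (i). Fix one, and condition on the history. This determines the blocks, which can be divided in at most $2^{n/k}\le e^{\beta n/4}$ ways. By Lemma \ref{unif}(b), each division satisfies (ii) with probability at most $e^{-\beta n}$.

For two pairings with the same history, the values of $(A\phi)(v)$ differ by at most $r\eta$ at every $v$. So the values of $|\phi|_F$ differ by at most $r\eta\sqrt n=r\eta^{1/4}\tau\sqrt n$. Put $a=1+(b+2+r)\eta^{1/4}$. If one pairing with a given history has $\phi\in(1+(b+2)\eta^{1/4})\cE_F$, then all of them have $\phi\in a\cE_F$. Summing over such histories, and over $\Lambda$, gives
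\[
\Pr(\phi\text{ splits})\le e^{-\beta n/2}\,\Pr(\phi\in a\cE_F).
\]
Integrate over $\phi$, and take $\eta$ so small that $a\le e^{\beta/4}$. By Lemma \ref{volume},
\begin{equation}\label{upper}
\E Y\le e^{-\beta n/4+o(n)}V_n .
\end{equation}

\noindent{\bf Lower bound.}
Call $F$ \emph{bad} if it is nice and carries a $(\l,\delta)$-wave $\psi$ with $\|\psi\|\le b\sqrt n$ and $|C_1(h)|<(\theta-4\e)n$. Fix such $F$ and $\psi$. We claim that, over the marks and $\xi$,
\begin{equation}\label{half}
\Pr(\psi+\xi\text{ splits})\ge1/2 .
\end{equation}
Given this, Lemma \ref{volume}(a) shows that $\E(Y\mid F)\ge e^{-o(n)}V_n$. Then \eqref{upper} gives $\Pr(F\text{ is bad})\le e^{-\beta n/4+o(n)}$, which proves the lemma.

To prove \eqref{half}, put $\phi=\psi+\xi$ and $\Lambda=\{\psi>h\}$. We have $|\psi|_F\le(b+1)\eta^{1/4}\tau\sqrt n$. So by Lemma \ref{volume}(a), $\phi$ lies in the required multiple of $\cE_F$ with probability $1-o(1)$.

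A vertex $v$ at which $\Lambda$ and $\{\phi>h\}$ differ has $|\psi(v)-h|\le\eta^{1/6}$ or $|\xi(v)|>\eta^{1/6}$. For small $\delta$ there are at most $\eta^{1/6}n$ vertices of the first kind. The expected number of the second kind is $O(\eta^{1/6}n)$, by Lemma \ref{volume}(b) and Chebyshev's inequality. So (i) holds with probability at least $3/4$ if $\eta$ is small.

It remains to verify (ii) with probability $1-o(1)$. Call a vertex \emph{fertile} if its ball of radius $L+k+3$ is a tree and, as the root of that tree, it is $(N,L)$-fertile for $\psi$. For small $\delta$ there are at least $(\theta-\e)n$ fertile vertices. We can divide the components of $\Gamma(h)$ into two classes $S_1,S_2$, each containing at least $\e n$ fertile vertices. Indeed, if one component contains $\e n$ of them, take it as $S_1$ and use the bound on $|C_1(h)|$. Otherwise add components to $S_1$ until it contains between $\e n$ and $2\e n$ of them. Every block lies in $S_1$ or in $S_2$. This defines $X_1$ and $X_2$, and no pair joins them. We must bound $\ov(X_1,X_2)$.

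Let $\cT$ be the finite set of colour pairs taken by points of $[h,h+3]^2$. For $\cS\subseteq\cT$ and $z\in K$, let $f_\cS(z)$ be the probability that the colour pair of $z+Z$ lies in $\cS$. This function is continuous, so $B_\cS=\{z\in K:f_\cS(z)>1/3\}$ is open. For small $\eta$ we have $f_\cS+f_{\cT\setminus\cS}>2/3$ on $K$. Hence one of $B_\cS$ and $B_{\cT\setminus\cS}$ has area at least $1/2$. Let $\cB$ consist of those sets $B_\cS$ with area at least $1/2$, together with their reflections in the diagonal. This is a finite family, fixed before $\delta$ is chosen.

For $B\in\cB$, a \emph{$B$-point} is a loose point $x$ in a block such that $(\psi([x']),\psi([x]))\in B$. Consider the event that a vertex is fertile, but that its component of $\Gamma(h)$ has no $B$-point within distance $L+2$ of it. For $\Psi_\l$ on $T$ this event has probability at most $(1-c)^N\le\e/4$, by Lemma \ref{tree}(b) applied at the first generation that witnesses fertility. The event depends on a bounded ball, $B$ is open, and the other conditions have boundaries of probability zero. So by the portmanteau theorem, for small $\delta$, the expected number of such vertices for $\psi$ is at most $\e n/3$. The variance over the marks is $O(n)$. Thus with probability $1-o(1)$ there are at most $\e n/2$ such vertices for each $B\in\cB$. A ball of radius $L+2$ has at most $r^{L+3}$ vertices, and so
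\begin{equation}\label{many}
\text{each of $X_1,X_2$ contains at least $\alpha n$ $B$-points, for every $B\in\cB$.}
\end{equation}

Fix marks satisfying \eqref{many}, and now reveal $\xi$, which determines the types. Let $N_1(\cS)$ be the number of points of $X_1$ with type in $\cS$. Let $N_2(\cS)$ be the number of points of $X_2$ with reversed type in $\cS$. Then
\[
\ov(X_1,X_2)\ge\min_{\cS\subseteq\cT}\big(N_1(\cS)+N_2(\cT\setminus\cS)\big).
\]
By \eqref{many} and Lemma \ref{volume}(b), for each $\cS$ one of the two terms has expectation at least $\alpha n/3-o(n)$ and variance $o(n^2)$. There are boundedly many sets $\cS$. So $\ov(X_1,X_2)\ge\alpha n/4$ with probability $1-o(1)$, and \eqref{half} follows.
\end{proof}

\subsection{Proof of Theorem \ref{wave}}

Fix $\l$. By Corollary \ref{cont}, we can choose $h_1<\dots<h_m$ so that $\theta(\l,h_1)\ge1-\e$, $\theta(\l,h_m)\le\e$, and consecutive values of $\theta(\l,h_j)$ differ by at most $\e$. Choose $k$ so that $\Pr(k\le|C(o)|<\infty)\le\e/2$ at each of these levels.

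For small $\delta$, \whp\ every $(\l,\delta)$-wave with $\|\psi\|\le b\sqrt n$ has two properties at each level $h_j$. By Lemma \ref{giant}, $|C_1(h_j)|\ge(\theta(\l,h_j)-4\e)n$. Also, at most $(\theta(\l,h_j)+\e)n$ vertices lie in components of size at least $k$, because this is a local condition and $F$ is nice. Since $\Gamma(h)$ decreases with $h$, it follows that for all $h$,
\[
|C_1(h)|\ge(\theta(\l,h)-5\e)n,\qquad|C_1(h)|+|C_2(h)|\le(\theta(\l,h)+2\e)n+2k .
\]
If $\l'$ is close enough to $\l$, then every $(\l',\delta/2)$-wave with $\|\psi\|\le b\sqrt n$ is a $(\l,\delta)$-wave, and $|\theta(\l',h)-\theta(\l,h)|\le\e$ for all $h$. Cover $I$ by finitely many such neighbourhoods, and rescale $\e$. \qed

\section{The eigenvectors of $G_r$}

To prove Theorem \ref{gauss}, we must show that a typical eigenvector does not keep a fixed part of its norm on $o(n)$ vertices. We do this by following the resolvent down to the scale of the eigenvalue spacing.

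\subsection{Estimates of the resolvent}

Fix $E$ in the interior of $I$. In this section $z=E+i\eta$, where $\eta\in(0,1]$ may depend on $n$, and $\kappa=(n\eta)^{-1/2}$.

For a set $Q$ of pairs of $F$, let $A^Q$ be the adjacency matrix with these pairs deleted. Let $P^Q$ be the diagonal matrix that counts the points of these pairs at each vertex. Define the symmetric matrix
\[
R^Q=(A^Q-iP^Q-z)^{-1}.
\]
The term $-iP^Q$ keeps the entries that we need bounded. Indeed, the resolvent identity gives $\im R^Q_{uu}=\sum_y(\eta+P^Q_{yy})|R^Q_{uy}|^2$. So if $u,u'$ are ends of pairs in $Q$, then
\begin{equation}\label{ward}
R^Q_{uu}\in\D:=\{w:|w|^2\le\im w\},\qquad|R^Q_{uu'}|\le1,\qquad\frac1n\sum_y|R^Q_{uy}|\le\kappa .
\end{equation}
Now let $Q\subseteq Q'$, with $|Q'|=O(1)$, and let $Y$ be the set of ends of pairs in $Q'\setminus Q$. Then $R^{Q'}=R^Q-R^QVR^{Q'}$, where $V$ is bounded and supported on $Y\times Y$. Hence, if $u$ is an end of a pair in $Q$ and $u'$ is an end of a pair in $Q'$,
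\begin{equation}\label{perturb}
|R^{Q'}_{uu'}-R^Q_{uu'}|=O\Big(\sum_{y\in Y}|R^Q_{uy}|\Big).
\end{equation}

For a point $x$, let $w_x=R^{\{xx'\}}_{[x][x]}\in\D$. Let $\mu_F=\mu_{F,z}$ be the empirical distribution of the $rn$ numbers $w_x$. With $v,x_j,y_j$ as in Lemma \ref{switch}, let $Q_v$ be the set of pairs at $v$. Let $W(F)$ be the $r\times r$ matrix of the entries of $R^{Q_v}$ at $[x_1'],\dots,[x_r']$.

\begin{lemma}\label{indep}
We have
\[
\E\big\|W(\tilde F)-\diag(w_{y_1}(F),\dots,w_{y_r}(F))\big\|=O(\kappa),\qquad
\E\,\frac1{rn}\sum_x|w_x(\tilde F)-w_x(F)|=O(\kappa).
\]
\end{lemma}

\begin{proof}
All the quantities are bounded, so events of probability $O(1/n)$ can be ignored. Let $Q^*$ consist of the pairs of $F$ containing the points $x_j,y_j$. The corresponding pairs of $\tilde F$ cover the same points. So $R^{Q^*}$ is the same matrix for both pairings.

Given $F$ and $y_j$, each end of each of the other pairs listed in $Q^*$ is a uniform vertex. Apply \eqref{ward} and \eqref{perturb} with $Q=\{y_jy_j'\}$ and $Q'=Q^*$. Up to an expected error $O(\kappa)$, the entry of $R^{Q^*}$ at $[y_j],[y_l]$ is $w_{y_j}(F)$ if $l=j$, and is zero otherwise.

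Next work in $\tilde F$, where the neighbours of $v$ are the $[y_j]$. By Lemma \ref{switch}, the points $\tilde y_j$ are uniform given $\tilde F$ and $(x_j)$. So \eqref{ward} and \eqref{perturb}, with $Q=Q_v$, show that these same entries of $R^{Q^*}$ equal those of $W(\tilde F)$, up to an expected error $O(\kappa)$. This proves the first estimate.

For the second, let $x$ be an independent uniform point. Its pair is outside $Q^*$ with probability $1-O(1/n)$. In each of $F$ and $\tilde F$, compare $w_x$ with the diagonal entry of $R^{Q^*\cup\{xx'\}}$ at $[x]$ in the same way.
\end{proof}

Suppose that $v$ has $r$ distinct neighbours other than itself, and let $W_0$ be $W=W(F)$ without its last row and column. Delete $v$, and remove the terms $-i$ at its first $r-1$ neighbours. By the resolvent identity, the block $S$ of the new resolvent at these neighbours satisfies $W_0=S+iSW_0$. Thus $(1-iS)(1+iW_0)=1$ and $S=W_0(1+iW_0)^{-1}$. The same holds with all $r$ neighbours. Writing ${\bf 1}$ for the vector of ones, the Schur complement formula gives
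\begin{align}
w_{x_r}&=J_z(W_0):=-\big(z+i+{\bf 1}^{\sf T}W_0(1+iW_0)^{-1}{\bf 1}\big)^{-1},\label{schur1}\\
(A-z)^{-1}_{vv}&=-\big(z+{\bf 1}^{\sf T}W(1+iW)^{-1}{\bf 1}\big)^{-1}.\label{schur2}
\end{align}
The substitution $m=w/(1+iw)$ maps the interior of $\D$ onto the open upper half plane $\HH$, and sends $w=i$ to $\infty$. For diagonal $W_0$ and $z=E$, it turns \eqref{schur1} into the usual tree recursion
\begin{equation}\label{rec}
m=-(E+m_1+\dots+m_{r-1})^{-1}.
\end{equation}
This has one constant solution $m_*$ in $\HH$. Let $w_*$ be the corresponding point of $\D$. For a probability measure $\mu$ on $\D$, put $\Phi(\mu)=\int|w-w_*|\,d\mu$.

Identify vectors with diagonal matrices. Let $U$ be the set of vectors in $\D^{r-1}$ with at most one coordinate equal to $i$. The rational function $J_z(W_0)$ is smooth near $z=E$, $W_0\in U$. To see this, multiply its numerator and denominator by $\det(1+iW_0)$. If no coordinate equals $i$, the denominator is nonzero since $\im(E+i+\sum m_j)\ge1$. If just the $j$th coordinate equals $i$, the denominator is $i\prod_{l\ne j}(1+iw_l)\ne0$, and $J_E=0$.

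A \emph{test} is a pair of Lipschitz functions $f:\D\to[0,1]$ and $g:\D^{r-1}\to[0,1]$, where $g$ has compact support in $U$. It defines a weakly continuous functional
\[
\Delta(\mu)=\Big(\int g\cdot(f\circ J_E)\,d\mu^{\otimes(r-1)}-\int f\,d\mu\Big)^+ .
\]

\begin{lemma}\label{tests}\
\begin{description}
\item[(a)] For each test, $\E\Delta(\mu_F)^2=O(\kappa+\eta)$.
\item[(b)] There is $\e_0>0$ such that if $0<\Phi(\mu)\le\e_0$, then $\Delta(\mu)>0$ for some test.
\end{description}
\end{lemma}

\begin{proof}
(a) Let ${\bf w}=(w_{y_1}(F),\dots,w_{y_{r-1}}(F))$. Given $F$, its law is $\mu_F^{\otimes(r-1)}$. For a clean choice, \eqref{schur1} gives
\[
g({\bf w})f(J_E({\bf w}))\le f(w_{x_r}(\tilde F))+O\big(\|W_0(\tilde F)-\diag{\bf w}\|+\eta\big).
\]
This follows from the smoothness of $J$ when $g({\bf w})>0$ and the error term is small, and is trivial otherwise. Multiply by $\Delta(\mu_F)$ and take expectations. By Lemma \ref{indep}, the error term has expectation $O(\kappa+\eta)$, and $\E|\Delta(\mu_{\tilde F})-\Delta(\mu_F)|=O(\kappa)$. Hence
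\[
\E\Big(\Delta(\mu_F)\int g\cdot(f\circ J_E)\,d\mu_F^{\otimes(r-1)}\Big)\le\E\big(\Delta(\mu_{\tilde F})f(w_{x_r}(\tilde F))\big)+O(\kappa+\eta).
\]
By Lemma \ref{switch}, the expectation on the right is $\E(\Delta(\mu_F)\int f\,d\mu_F)$. Subtracting it gives (a).

(b) Suppose that $\Phi(\mu)$ is small and that every test gives $\Delta(\mu)=0$. Then $\mu$ dominates the image under $J_E$ of the restriction of $\mu^{\otimes(r-1)}$ to $U$. We show that $\mu$ is the point mass at $w_*$.

Let $s=\mu(\{i\})$ and $t=\mu(\partial\D)$, so that $s\le t$ and $t$ is small. On $U$, the output of \eqref{rec} is $\infty$ only if all inputs are real. The complement of $U$ has measure at most $r^2t^2$. Thus $s\le(r^2+1)t^2$. If no input is $\infty$ and some input is in $\HH$, then the output is in $\HH$. Thus $t\le rs+t^2=O(t^2)$, and so $t=0$. In the variable $m$, therefore, $\mu$ is a law on $\HH$ which is preserved by \eqref{rec} with independent inputs.

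Let $\chi(m)=|m-m_*|^2/\im m$. This function is strictly convex on $\HH$, and has compact sublevel sets. It is a function of the hyperbolic distance to $m_*$, so it is preserved by $m\mapsto-(E+(r-1)m)^{-1}$. Hence in \eqref{rec},
\begin{equation}\label{jensen}
\chi(m)=\chi\Big(\frac{\sum_jm_j}{r-1}\Big)\le\frac{\sum_j\chi(m_j)}{r-1}.
\end{equation}

We check that $\E\chi<\infty$ under $\mu$. Apply \eqref{rec} twice, starting from $(r-1)^2$ independent inputs. Suppose that at most one input has $\chi>1$. Then all but at most one of the $r-1$ intermediate values have $\chi\le1$. The remaining one is bounded, because one of its inputs has imaginary part bounded below. So the sum of the intermediate values lies in a fixed compact subset of $\HH$, and the output has $\chi\le c_0$ for a constant $c_0$. In any case, by \eqref{jensen}, $\chi$ at the output is at most its largest value at an input. So for every $M$,
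\[
\E\min(\chi,M)\le c_0+r^4\,\Pr(\chi>1)\,\E\min(\chi,M).
\]
For small $\Phi(\mu)$ we have $r^4\Pr(\chi>1)\le1/2$, and so $\E\chi\le2c_0$.

The two sides of \eqref{jensen} now have the same finite expectation. By strict convexity, $m_1=m_2$ almost surely. As they are independent, $\mu$ is a point mass, and it must be at $m_*$.
\end{proof}

\begin{lemma}\label{local}
Suppose that $\eta_n\to0$ and $n\eta_n\to\infty$. For a uniform vertex $v$,
\[
\im(A-E-i\eta_n)^{-1}_{vv}\to\pi\rho(E)\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}
Write $\Phi_\eta=\Phi(\mu_{F,E+i\eta})$. Each $w_x$ is a holomorphic function of $z\in\HH$, bounded by one. By Cauchy's estimate, $\Phi_\eta$ is $1$-Lipschitz in $\log\eta$.

Fix $0<\e\le\e_0/2$. The set of $\mu$ with $\e\le\Phi(\mu)\le2\e$ is compact. By Lemma \ref{tests}(b), there are finitely many tests whose maximum is bounded away from zero on this set. By Lemma \ref{tests}(a),
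\begin{equation}\label{gap}
\Pr(\e\le\Phi_\eta\le2\e)=O\big((n\eta)^{-1/2}+\eta\big),
\end{equation}
with a constant depending only on $r,E,\e$.

For a fixed $\eta_*>0$, polynomial approximation shows that all but $o(n)$ of the numbers $w_x$ of a nice pairing converge to their value on $T$. That value tends to $w_*$ as $\eta_*\to0$. So for a small constant $\eta_*$ we have $\Phi_{\eta_*}<\e$ \whp. Consider the scales $\eta_*e^{-\e j}\ge\eta_n$, $j=0,1,\dots$. If $\Phi_{\eta_*}<\e$ and $\Phi_{\eta_n}>2\e$, then $\e\le\Phi_\eta\le2\e$ at one of these scales. Summing \eqref{gap} over them gives
\[
\Pr(\Phi_{\eta_n}>2\e)=O\big((n\eta_n)^{-1/2}+\eta_*\big)+o(1).
\]
Since $\eta_*$ and $\e$ are arbitrarily small, $\Phi_{\eta_n}\to0$ in probability.

By Lemmas \ref{switch} and \ref{indep}, $W(F)$ now tends in probability to $w_*$ times the identity. So \eqref{schur2} tends to $-(E+rm_*)^{-1}$. This is the boundary value of the resolvent of $T$, and its imaginary part is $\pi\rho(E)$.
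\end{proof}

\subsection{Proof of Theorem \ref{gauss}}

For $M>0$ let $t_M(\psi)=n^{-1}\sum_v\psi(v)^2\,1\{|\psi(v)|\ge M\}$. Let $Y_M$ be the supremum of $n^{-1}\sum_it_M(\psi_i)$ over the choices of eigenbasis. We first show that
\begin{equation}\label{ui}
\lim_{M\to\infty}\limsup_{n\to\infty}\E Y_M=0 .
\end{equation}
It is enough to show that $\E Y_M\to0$ whenever $M=M(n)\to\infty$ with $M=o(n)$. Put $\eta=M/n$ and
\[
\rho_v(E)=\frac1\pi\im(A-E-i\eta)^{-1}_{vv}=\sum_{j=1}^n\frac{\psi_j(v)^2}{n}\cdot\frac{\eta/\pi}{(E-\l_j)^2+\eta^2}.
\]
Both $\rho_v$ and $\rho$ are probability densities. For a uniform vertex $v$, Lemma \ref{local} and dominated convergence give
\[
\E\int|\rho_v-\rho|=2\,\E\int(\rho-\rho_v)^+\to0 .
\]
If $|\psi_j(v)|\ge M$, then $\rho_v\ge M/(2\pi)$ on $[\l_j-\eta,\l_j+\eta]$. This interval carries half the mass of the $j$th term of $\rho_v$. So once $M/(2\pi)\ge2\max\rho$,
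\[
\sum_{j:\,|\psi_j(v)|\ge M}\frac{\psi_j(v)^2}n\le2\int_{\{\rho_v\ge M/(2\pi)\}}\rho_v\le4\int|\rho_v-\rho| .
\]
The right side does not depend on the basis. Averaging over $v$ proves \eqref{ui} for $F$, and hence for $G_r$.

We now use the following result.

\begin{theorem}[Backhausz and Szegedy \cite{BS}]\label{BSthm}
Let $r\ge3$ and $\e>0$ be constant. \Whp, for every eigenvector $\psi$ of $G_r$ with $\sum_v\psi(v)=0$ and $\|\psi\|^2=n$, there are $\sigma\in[0,1]$ and $\l'\in I$ such that $\dist(\cL(\psi),\sigma\Psi_{\l'})\le\e$.
\end{theorem}

We may let $\e$ tend to zero slowly in Theorem \ref{BSthm}. By the Kesten--McKay law, \whp\ all but $o(n)$ eigenvalues lie in $I$. Their eigenvectors have sum zero, since $r\notin I$.

Fix a small $\gamma>0$ and a constant $M$. Suppose that $\l_i\in I$ and $t_M(\psi_i)\le\gamma$. Then the average of $\min(\psi_i(v)^2,M^2)$ is at least $1-\gamma$. This is a bounded continuous statistic, so $\sigma^2\ge1-\gamma-o(1)$ for $\psi_i$. The eigenvalue equation passes to weak limits, and a nonzero process satisfies it for at most one eigenvalue. By compactness it follows that $\l'=\l_i+o(1)$. So if $\gamma$ is small in terms of $\delta$, then $\psi_i$ is a $(\l_i,\delta)$-wave for large $n$.

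At most $nY_M/\gamma$ indices have $t_M(\psi_i)>\gamma$. By \eqref{ui} and Markov's inequality, the limit superior of the probability that this number exceeds $\delta n/2$ can be made arbitrarily small by the choice of $M$. The theorem follows. \qed

\subsection{Proof of Theorem \ref{main} and Corollary \ref{nodal}}

Continuity of $\theta$ is Corollary \ref{cont}. Given $\e$, take $\delta\le\e$ from Theorem \ref{wave} with $b=1$, and apply Theorem \ref{gauss}. This proves Theorem \ref{main}. Applying it to the bases $(\psi_i)$ and $(-\psi_i)$ gives Corollary \ref{nodal}(b).

The number of positive nodal domains is the sum of $1/|C(v)|$ over the vertices with $\psi(v)>0$, where $C(v)$ is the domain containing $v$. Omitting domains with more than $k$ vertices changes this sum by at most $n/k$. What remains is a local statistic, which is almost surely continuous under $\Psi_\l$. Negative domains are treated in the same way. So part (a) follows from Theorem \ref{gauss} and the compactness of $I$.

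Let $f(g)$ be the covariance of $\Psi_\l$ at distance $g$. Then $f(0)=1$, $f(1)=\l/r$, and $(r-1)f(g+1)=\l f(g)-f(g-1)$ for $g\ge1$. If $\l<2\sqrt{r-1}$, then either $f(1)<0$ or the characteristic roots are not real. In both cases $f(g)<0$ for some $g$. The Gaussian variables $\Psi_\l(v)-f(g)\Psi_\l(o)$, for $v$ at distance $g$, are independent of $\Psi_\l(o)$. So with positive probability $\Psi_\l$ is positive at $o$ and negative at all these $v$. Hence $\nu(\l)>0$.

Finally, adjacent values of $\Psi_\l$ have the same sign with probability $\pi^{-1}\arccos(-\l/r)$. Applying \eqref{excess} to $\{\Psi_\l>0\}$ gives
\[
(r-2)\,\theta(\l,0)\ge\frac r{2\pi}\arccos(-\l/r)-1 .
\]
This is positive when $\l>-r\cos(2\pi/r)$. For $r\ge8$ we have $r\cos(2\pi/r)\ge r/\sqrt2>2\sqrt{r-1}$. The statement for $r=3$ is \eqref{cubic}. \qed

\end{document}
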